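\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks,linkcolor=blue,citecolor=red]{hyperref}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\Ric}{\mathrm{Ric}}
\newcommand{\Rm}{\mathrm{Rm}}
\newcommand{\MA}{\mathrm{MA}}
\newcommand{\cL}{\mathcal L}
\newcommand{\ddb}{\sqrt{-1}\,\partial\bar\partial}
\DeclareMathOperator{\Hess}{Hess}
\DeclareMathOperator{\Aut}{Aut}

\begin{document}
\title[Curvature of K\"ahler--Ricci Shrinker Threefolds]{Gradient Shrinking
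K\"ahler--Ricci Solitons of Complex Dimension Three Have Bounded Curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every complete gradient shrinking K\"ahler--Ricci soliton of
complex dimension three has bounded curvature, and that its curvature tensor
is bounded by a multiple of its scalar curvature. This extends the theorem of
Li--Wang from surfaces to threefolds. We start from the scalar curvature bound
of Li--Zhang. If the full curvature were unbounded, a flat complex line would
split off at the curvature scale, and a Ricci-flat ALE surface would appear in
a transversal to the soliton field, near one fiber of the Fano fibration of
Sun--Zhang. When this fiber is a point or a curve, we exclude the ALE surface
by symplectic surgery. When it is a del Pezzo surface, we exclude it by an
estimate, modulo automorphisms, for approximate K\"ahler--Ricci flows.
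\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Shrinking Ricci solitons were introduced by Hamilton as self-similar solutions
of the Ricci flow, and they serve as models for its finite-time singularities.
In this paper a \emph{K\"ahler--Ricci shrinker} is a connected complete
K\"ahler manifold $(X,g,J,\omega)$ with a smooth function $f$ such that
\begin{equation}\label{eq:soliton}
\Ric+\Hess f=g,\qquad R+|\nabla f|^2=2f .
\end{equation}
The second equation only fixes the additive constant in $f$.

A basic question about a noncompact shrinker is whether its curvature is
bounded, that is, whether the flow it generates is of Type~I. In real
dimension four, Munteanu--Wang \cite{MW} showed that a bound for $R$ implies
$|\Rm|\le CR$. Li--Wang \cite{LW} proved that every K\"ahler--Ricci shrinker
surface has bounded curvature. Together with \cite{CDS,CCD,BCCD}, this
completed the classification in complex dimension two.

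In higher dimensions, Sun--Zhang \cite{SZ} showed that every K\"ahler--Ricci
shrinker is a Fano fibration over an affine cone, and Li--Zhang \cite{LZ}
recently proved that its scalar curvature is bounded. Bounds for the full
curvature tensor have required further hypotheses. For example,
Conlon--Deruelle \cite{CD} obtain quadratic curvature decay for shrinkers on
resolutions of K\"ahler cones, and Li--Ou--Qu--Wu \cite{LOQW} obtain bounded
curvature in real dimension five when the scalar curvature is constant. We
settle the question for K\"ahler threefolds, with no further hypothesis.

\begin{theorem}\label{thm:main}
Let $(X,g,J,f)$ be a K\"ahler--Ricci shrinker of complex dimension three. Then
its curvature tensor is bounded. Moreover, there is a constant $C$, depending
on the shrinker, such that
\[
|\Rm|\le CR\qquad\text{on }X .
\]
\end{theorem}

As a consequence, the models at infinity are smooth and belong to a known list.

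\begin{corollary}\label{cor:infinity}
Let $X$ be as in Theorem~\ref{thm:main}, and let $x_i$ tend to infinity along
an integral curve of $\nabla f$. A subsequence of $(X,g,J,x_i)$ converges
smoothly to $\C\times Z$, where $Z$ is a K\"ahler--Ricci shrinker surface.
Thus $Z$ is a del Pezzo surface with its soliton metric, $\C^2$,
$\C\times\CP^1$, the Feldman--Ilmanen--Knopf shrinker, or the shrinker of
\cite{BCCD}.
\end{corollary}

Our starting point is the work of Chang--Lin--Qiu \cite{CLQ} on
five-dimensional Sasaki--Ricci shrinkers. Following Naber \cite{Nab}, they
divide the potential by the length of its gradient, so that $\nabla f$ and
$J\nabla f$ span a flat complex line at infinity. They work on local
transversals, with no need for a leaf space. They also obtain pointwise bounds
from weighted integral identities, after dividing by a positive supersolution.
In \cite{CLQ} the splitting is a consequence of the curvature bound. We reverse
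this order and carry out the splitting at the scale of a hypothetical curvature
blow-up. The weighted argument then places the remaining factor, a Ricci-flat
ALE surface, in a transversal to the soliton field and close to a single fiber
$E$ of the Fano fibration (Theorem~\ref{thm:bubble}). There are two cases.

If $E$ is a point or a curve, then there is no room for an ALE surface near $E$
(Theorem~\ref{thm:nobubble}). Topological obstructions to ALE limits of
solitons were used by Chow--Freedman--Shin--Zhang \cite{CFSZ}. The closest
results are the Type~I theorems for K\"ahler--Ricci flows on compact surfaces,
due to Conlon--Hallgren--Ma \cite{CHM}, Cifarelli--Conlon--Hallgren--Zhang
\cite{CCHZ} and Xu--Zhang \cite{XZ}, in which the same fibers occur. Our
transversals do not evolve by the Ricci flow, so we give a static argument. It
uses the symplectic rational blow-up \cite{Kho} and McDuff's theory of ruled
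surfaces \cite{McD}; compare Evans--Smith \cite{ES}.

If $E$ is a del Pezzo surface, there is no such obstruction. In this case the
K\"ahler reductions of $X$ solve the normalized K\"ahler--Ricci flow on $E$ up
to an integrable error. (Reduction and the flow were related by La Nave--Tian
\cite{LT}.) We show that the volume forms of such an approximate flow stay
bounded modulo automorphisms (Theorem~\ref{thm:flow}). The main difficulty is
that $E$ may carry a soliton which is not Einstein, while the reduced metrics
need not have any symmetry. Our proof combines the $H$-functional
\cite{TZZZ,He,DS}, a finite-dimensional form of the Chebyshev transform of Witt
Nystr\"om \cite{WN}, and the degeneration method of Berndtsson--Lempert
\cite{BL}.

\begin{remark}
The proof depends on the preprints \cite{LZ} and \cite{SZ} only through the
statements quoted in Theorem~\ref{thm:input}. It uses the classification of
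Ricci-flat K\"ahler ALE surfaces and of del Pezzo surfaces, and we make no
claim in complex dimension four or higher.
\end{remark}

\textbf{Organization.} Section~\ref{sec:prelim} states the results that we
quote. Section~\ref{sec:weighted} proves the weighted maximum principle and a
gradient estimate for homogeneous functions. Section~\ref{sec:split} produces
the ALE surface. Sections~\ref{sec:curves} and~\ref{sec:dP} treat the two kinds
of fibers. Theorem~\ref{thm:main} and Corollary~\ref{cor:infinity} are proved
in Section~\ref{sec:proof}.

\section{Preliminaries}\label{sec:prelim}

We write $A\asymp B$ if $C^{-1}B\le A\le CB$ for a uniform constant $C$.

\subsection{Shrinkers and Fano Fibrations}

From now on $X$ is a K\"ahler--Ricci shrinker of complex dimension three. With
$L_f=\Delta-\nabla_{\nabla f}$, the standard identities are
\begin{equation}\label{eq:identities}
\begin{gathered}
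L_ff=6-2f,\qquad L_fR=2R-2|\Ric|^2,\\ L_f\Rm=2\,\Rm+\Rm*\Rm .
\end{gathered}
\end{equation}
One has $R\ge0$ \cite{Che}, and $R>0$ unless $X$ is flat. In particular
$\sqrt{2f}$ is $1$-Lipschitz. The function $f$ grows quadratically and the
volume grows at most polynomially \cite{CZ}. By \eqref{eq:soliton}, $\omega$ is
the curvature form of the metric on $-K_X$ given by the volume form
$e^{-f}\omega^3$.

The field $\nabla f$ and the Killing field $J\nabla f$ generate a holomorphic
action $\Psi_\zeta$, $\zeta\in\C$, whose restriction to real $\zeta$ is the
flow of $\nabla f$. The associated Ricci flow is
\begin{equation}\label{eq:flow}
g(t)=(1-2t)\,\Psi_{-\frac12\log(1-2t)}^*\,g,\qquad t<\tfrac12 .
\end{equation}
A holomorphic function $h$ is \emph{homogeneous of weight $a$} if
$h\circ\Psi_\zeta=e^{a\zeta}h$.

\begin{theorem}\label{thm:input}
Suppose that $X$ is noncompact.
\begin{enumerate}
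\item \textup{(Li--Zhang \cite[Theorem~1.1]{LZ})} $R\le R_0$ for a constant
$R_0>0$.
\item \textup{(Li--Wang \cite[Theorem~1.2]{LWheat})} There is $\kappa>0$ such
that $\operatorname{Vol}B(x,r)\ge\kappa r^6$ whenever $R\le r^{-2}$ on
$B(x,r)$.
\item \textup{(Sun--Zhang \cite{SZ})} There are homogeneous holomorphic
functions $h_1,\dots,h_m$ of weights $a_1,\dots,a_m>0$ such that
$\pi=(h_1,\dots,h_m)$ is a proper map with connected fibers onto a normal
affine variety $Y\subset\C^m$.
\end{enumerate}
\end{theorem}

\subsection{Ricci-Flat Surfaces and Bubbles}

By an \emph{ALE surface} we mean a complete, connected, nonflat, Ricci-flat
K\"ahler surface $N$ with Euclidean volume growth. By \cite{CN,BKN}, its
K\"ahler structure is smoothly asymptotic to a flat cone $\C^2/\Gamma$, where
$\Gamma\subset U(2)$ is nontrivial and acts freely on the unit sphere. Its
fundamental group is finite. The classification of Kronheimer \cite{Kro},
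\c{S}uvaina \cite{Suv} and Wright \cite{Wri} shows that $N$ is diffeomorphic
to the Milnor fiber of a $\mathbb Q$-Gorenstein smoothing of $\C^2/\Gamma$,
where either $\Gamma\subset SU(2)$ or $\Gamma$ is cyclic of type
$\frac1{dp^2}(1,dpq-1)$ with $p\ge2$ and $\gcd(p,q)=1$. We need only the
resulting alternative:
\begin{enumerate}
\item[(A)] $H_2(N;\Z)$ contains a class of self-intersection $-2$; or
\item[(B)] $N$ is a rational homology ball and $\Gamma$ has type
$\frac1{p^2}(1,pq-1)$.
\end{enumerate}
In case (B) the exceptional set of the minimal resolution of $\C^2/\Gamma$ is a
chain of rational curves $C_1,\dots,C_k$ with $C_j^2=-b_j$. The string
$[b_1,\dots,b_k]$ arises from $[4]$ by reversals and by the move
$[b_1,\dots,b_k]\mapsto[2,b_1,\dots,b_{k-1},b_k+1]$; see
\cite[Proposition~3.11]{KSB}. Hence
\begin{equation}\label{eq:wahl}
b_1+\dots+b_k=3k+1 .
\end{equation}

\begin{definition}
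Let $\omega_i$ be K\"ahler forms on a complex surface $(S,J)$. A \emph{bubble}
of $(S,\omega_i)$ consists of an ALE surface $N$, constants $Q_i>0$, and smooth
embeddings $\iota_i:N_i\to S$ of open sets exhausting $N$, such that
$(Q_i\iota_i^*\omega_i,\iota_i^*J)$ converges in $C^\infty_{\rm loc}$ to the
K\"ahler structure of $N$. It \emph{concentrates on} a compact set $E\subset S$
if, for each compact $K\subset N$ and each neighborhood $U$ of $E$, we have
$\iota_i(K)\subset U$ for all large $i$.
\end{definition}

\subsection{Metrics on the Anticanonical Bundle}

Let $F$ be a del Pezzo surface and put $V_k=H^0(F,-kK_F)$. A \emph{potential}
$\psi$ is a smooth positively curved metric on $-K_F$, written additively. Thus
$e^{-\psi}$ is a volume form and $\omega_\psi=\ddb\psi$ is a K\"ahler form. Set
\begin{gather*}
\cL(\psi)=-\log\int_Fe^{-\psi},\qquad \mu(\psi)=e^{\cL(\psi)-\psi},\qquad
\MA(\psi)=\frac{\omega_\psi^2}{\int_F\omega_\psi^2},\\
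u(\psi)=\log\frac{\MA(\psi)}{\mu(\psi)},\qquad
H(\psi)=-\int_Fu(\psi)\,\mu(\psi).
\end{gather*}
So $u$ is the Ricci potential, and $H$ is the entropy of the probability
measure $\mu$ relative to $\MA$. The functional $\cL$ is increasing in $\psi$
and invariant under $\Aut(F)$. Fix a potential $\psi_*$ for which
$dV=e^{-\psi_*}$ has mass one. We use the following facts.

\begin{enumerate}
\item[(P1)] (Ko{\l}odziej \cite{Kol}) A bound for $\MA(\psi)/dV$ in $L^2(dV)$
implies a bound for the oscillation of $\psi-\psi_*$.

\item[(P2)] (Bergman kernel asymptotics \cite[Theorem~4.1.1]{MM}) Let
$\{\varsigma_\alpha\}$ be a basis of $V_k$ which is orthonormal for
$\int|\cdot|^2e^{-k\psi}dV$, and let $d_k=\dim V_k$. As $k\to\infty$, the
density of
\[
\nu_k(\psi)=d_k^{-1}\sum_\alpha|\varsigma_\alpha|^2e^{-k\psi}dV
\]
converges uniformly to that of $\MA(\psi)$. In particular
$\frac1k\log\sum|\varsigma_\alpha|^2\to\psi$ uniformly. The convergence is
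uniform over compact smooth families of potentials.

\item[(P3)] (Berndtsson \cite{Ber}) Let $\phi_\tau$, $\tau\in\C$, be a smooth
family of potentials which is plurisubharmonic on $F\times\C$. Give $V_j$,
$j\ge0$, the norms $\|v\|_\tau^2=\int|v|^2e^{-(j+1)\phi_\tau}$. For every
holomorphic family $\vartheta_\tau\in V_j^*$, the logarithm of the dual norm
$\|\vartheta_\tau\|_\tau$ is subharmonic. For $j=0$ this says that
$\cL(\phi_\tau)$ is subharmonic.

\item[(P4)] If such a family depends only on $r=\operatorname{Re}\tau$, then
\[
\frac{d^2}{dr^2}\cL(\phi_r)\ge\int_F\bigl(\ddot\phi-\phi^{j\bar l}
\dot\phi_j\dot\phi_{\bar l}\bigr)\,\mu(\phi_r)\ge0 .
\]
Indeed, the left side equals $\int\ddot\phi\,\mu$ minus the variance of
$\dot\phi$, and the variance is bounded by Futaki's weighted Poincar\'e
inequality \cite{Fut}. The integrand is nonnegative, and it vanishes exactly
where $\ddb\phi$ is degenerate on $F\times\C$.
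\end{enumerate}

\section{Weighted Estimates for Homogeneous Functions}\label{sec:weighted}

The next lemma is the integral argument of \cite[Section~4]{CLQ}, with the
scalar curvature replaced by an arbitrary positive supersolution.

\begin{lemma}\label{lem:max}
Let $\beta>0$ be smooth, let $v\in L^2(X,e^{-f})$ be locally Lipschitz, and let
$c\in\R$. Suppose that on the open set $\{v>\beta\}$ the function $v$ is smooth
and
\[
L_fv\ge cv,\qquad L_f\beta\le c\beta .
\]
If $v\le\beta$ at one point, then $v\le\beta$ on $X$.
\end{lemma}

\begin{proof}
On $\{v>\beta\}$ we have
\[
\operatorname{div}\bigl(\beta^2e^{-f}\nabla(v/\beta)\bigr)
=e^{-f}(\beta L_fv-vL_f\beta)\ge0 .
\]
Let $w=(v/\beta-1-\varepsilon)_+$ with $\varepsilon>0$. Let $\chi$ be a
compactly supported cutoff which equals one on a ball of radius $r$ about a
fixed point and satisfies $|\nabla\chi|\le1/r$. Testing with $\chi^2w$ gives
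\[
\int\chi^2|\nabla w|^2\beta^2e^{-f}\le4\int|\nabla\chi|^2w^2\beta^2e^{-f}
\le\frac4{r^2}\int v^2e^{-f}.
\]
Letting $r\to\infty$ shows that $w$ is constant, hence zero. Now let
$\varepsilon\to0$.
\end{proof}

\begin{proposition}\label{prop:growth}
Suppose that $X$ is noncompact, and put $\varrho=\sum_j|h_j|^{2/a_j}$. Outside
a compact set,
\[
\varrho\asymp f\qquad\text{and}\qquad|\nabla h_j|\le Cf^{(a_j-1)/2}.
\]
\end{proposition}

\begin{proof}
Along the flow of $\nabla f$ we have $\frac d{dt}\varrho=2\varrho$ and
$2f-R_0\le\frac d{dt}f\le2f$. Choose $f_0\ge R_0$ so large that the compact set
$\pi^{-1}(0)$ lies in $\{f<f_0\}$. Every point of $\{f\ge f_0\}$ has the form
$\Psi_t(x)$ with $t\ge0$ and $f(x)=f_0$. Since $\varrho\asymp1$ on the compact
set $\{f=f_0\}$, both $\varrho$ and $f$ are comparable to $e^{2t}$ at that
point.

Write $h=h_j$, $a=a_j$ and $b=(a-1)/2$. We have shown that $h$ grows
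polynomially, so $h\in L^2(e^{-f})$. Since $L_fh=-ah$, integration by parts
with a cutoff shows that $v=|\nabla h|$ lies in $L^2(e^{-f})$. The Bochner
formula reads
\[
\tfrac12L_f|\nabla h|^2=|\Hess h|^2+(1-a)|\nabla h|^2 ,
\]
so $L_fv\ge-2bv$ wherever $v>0$. For each real $q$, \eqref{eq:soliton} and
\eqref{eq:identities} give $L_ff^q=-2qf^q+O(f^{q-1})$. Therefore
\[
(L_f+2b)(f^b-Bf^{b-1})\le(C-2B)f^{b-1}+CBf^{b-2}
\]
for $B>0$ and large $f$. Take $B=C$. Outside a compact set, $f^b-Bf^{b-1}$ is
then a positive supersolution. Extend it to a smooth positive function on $X$,
and let $\beta$ be a multiple of this extension which exceeds $v$ on that
compact set. Lemma~\ref{lem:max} gives $v\le\beta$.
\end{proof}

\section{Splitting at the Curvature Scale}\label{sec:split}

\begin{proposition}\label{prop:split}
If $\sup_X|\Rm|=\infty$, then there are points $x_i\to\infty$ and numbers
$Q_i\to\infty$ such that $(X,Q_ig,J,x_i)$ converges smoothly to $\C\times N$,
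where $N$ is an ALE surface. With $\lambda_i=|\nabla f|(x_i)$, the fields
$Q_i^{-1/2}\lambda_i^{-1}\nabla f$ converge locally uniformly to the unit field
$V$ in the real direction of $\C$.
\end{proposition}

\begin{proof}
Let $Q(\sigma)$ be the maximum of $|\Rm|$ on $\{\sqrt{2f}\le\sigma\}$. For each
$i$ there is $\sigma_i$ such that
\[
Q_i:=Q(\sigma_i)\ge i^4,\qquad Q(\sigma_i+iQ_i^{-1/2})\le4Q_i .
\]
To find it, start from any $\sigma$ with $Q(\sigma)\ge i^4$, and replace
$\sigma$ by $\sigma+iQ(\sigma)^{-1/2}$ as long as the second inequality fails.
The increments decrease geometrically and $Q$ is locally bounded, so the
process stops. Choose $x_i\in\{\sqrt{2f}\le\sigma_i\}$ with $|\Rm|(x_i)=Q_i$.
Then $x_i\to\infty$, and $\lambda_i^2\ge2f(x_i)-R_0\to\infty$.

Put $g_i(t)=Q_ig(t/Q_i)$ and $g_i=g_i(0)$. For $t\le0$ the diffeomorphisms in
\eqref{eq:flow} do not increase $f$. Hence, on
$B_{g_i}(x_i,i)\times(-\infty,0]$,
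\[
|\Rm(g_i(t))|\le4,\qquad0\le R(g_i(t))\le R_0/Q_i .
\]
By Shi's local estimates and Theorem~\ref{thm:input}(2), a subsequence of
$(X,g_i,J,x_i)$ converges smoothly to a complete nonflat K\"ahler manifold
$X_\infty$ with Euclidean volume growth.

We next repeat the Ricci estimate of B.~Wang \cite{Wan}. Consider a backward
parabolic ball of radius one, centered at time zero at a point of
$B_{g_i}(x_i,i-2)$. The flow $g_i(t)$ has uniformly bounded geometry there.
Integrating $(\partial_t-\Delta)R=2|\Ric|^2$ against a spatial cutoff bounds
the space-time integral of $|\Ric|^2$ over the ball of half the radius by
$C/Q_i$. Since $(\partial_t-\Delta)|\Ric|^2\le C|\Ric|^2$, the parabolic mean
value inequality gives
\begin{equation}\label{eq:ricci}
|\Ric(g_i)|_{g_i}\le CQ_i^{-1/2}\qquad\text{on }B_{g_i}(x_i,i-2).
\end{equation}
In particular $X_\infty$ is Ricci-flat.

The normalized potential $f_i=Q_i^{1/2}\lambda_i^{-1}(f-f(x_i))$ has
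$g_i$-gradient $Q_i^{-1/2}\lambda_i^{-1}\nabla f$, which is a unit vector at
$x_i$. By \eqref{eq:soliton} and \eqref{eq:ricci},
\[
|\Hess f_i|_{g_i}=Q_i^{1/2}\lambda_i^{-1}\,|Q_i^{-1}g_i-\Ric|_{g_i}
\le C\lambda_i^{-1}\longrightarrow0 .
\]
Thus the gradients subconverge to a parallel unit field $V$, and $JV$ is
parallel as well. The universal cover of $X_\infty$ splits off the
corresponding factor $\C$. The deck group acts on this factor by translations.
It is finite because of the Euclidean volume growth, so it acts trivially on
$\C$. Hence $X_\infty=\C\times N$, and $N$ is an ALE surface.
\end{proof}

\begin{theorem}\label{thm:bubble}
Suppose that $\sup_X|\Rm|=\infty$. Then there are $h\in\{h_1,\dots,h_m\}$, a
fiber $E=\pi^{-1}(y)$ contained in the smooth surface $S=\{h=1\}$, and
$\zeta_i\in\C$ with $\operatorname{Re}\zeta_i\to\infty$, such that the K\"ahler
forms
\[
\omega_i=(\Psi_{\zeta_i}^*\omega)|_S
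\]
have a bubble which concentrates on $E$. Each $\omega_i$ is the curvature form
of a metric on $-K_S$.
\end{theorem}

\begin{proof}
After passing to a subsequence, one of the $h_j$, say $h$ of weight $a$,
satisfies $|h(x_i)|^{2/a}\ge\varrho(x_i)/m$ for all $i$. By
Proposition~\ref{prop:growth}, $|h(x_i)|\asymp f(x_i)^{a/2}$. Since
$dh(\nabla f)=ah$, the surface $S$ is smooth with trivial normal bundle. So
$K_S\cong K_X|_S$, which proves the last assertion.

Consider the holomorphic functions
\[
w_i=a^{-1}Q_i^{1/2}\lambda_i\Bigl(\frac h{h(x_i)}-1\Bigr).
\]
They vanish at $x_i$, and Proposition~\ref{prop:growth} gives
$|\nabla w_i|_{g_i}\le C$ on $B_g(x_i,1)$. The derivative of $w_i$ along
$Q_i^{-1/2}\lambda_i^{-1}\nabla f$ is $h/h(x_i)$, which tends to one. So a
subsequence converges smoothly to a function $z+w_N$, where $z$ is the
coordinate of $\C$ vanishing at the basepoint and $w_N$ is holomorphic on $N$
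with bounded gradient. If $w_N$ were nonconstant, the tangent cone at infinity
$\C^2/\Gamma$ would split off a line, by Cheeger--Colding--Minicozzi
\cite{CCM}. This is impossible, so $w_N=0$.

By the implicit function theorem, the complex surfaces
$\{w_i=0\}=\{h=h(x_i)\}$ contain embedded graphs over an exhaustion of
$\{0\}\times N$, and these graphs converge smoothly to $\{0\}\times N$. Choose
$\zeta_i$ with $e^{a\zeta_i}=h(x_i)$. Applying $\Psi_{-\zeta_i}$ to the graphs
gives a bubble of $(S,\omega_i)$.

Finally, the components of $\pi\circ\Psi_{-\zeta_i}$ are $e^{-a_j\zeta_i}h_j$,
and $|e^{\zeta_i}|^2\asymp f(x_i)$. By Proposition~\ref{prop:growth}, on
$B_g(x_i,1)$ they are bounded and have gradient $O(f(x_i)^{-1/2})$. Along a
subsequence they converge uniformly to the coordinates of a point $y\in Y$.
Since $\pi$ is proper, the bubble concentrates on $\pi^{-1}(y)$.
\end{proof}

\section{Fibers of Dimension at Most One}\label{sec:curves}

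By a \emph{model} we mean one of the following four maps
$\varpi:M\to\CP^l$, where $0\in\C^l\subset\CP^l$:
\begin{enumerate}
\item the identity of $\CP^2$, or the blow-up of $\CP^2$ at $0$;
\item the projection $\CP^1\times\CP^1\to\CP^1$, or its composition with the
blow-up of a point over $0$.
\end{enumerate}
In each case $M$ is a del Pezzo surface. Put $U_r=\varpi^{-1}(\{|z|<r\})$.
Dilations of $\C^l$ lift to $M$, so all the $U_r$ are biholomorphic.

\begin{theorem}\label{thm:nobubble}
Let $\varpi$ be a model. Let $\omega_i$ be K\"ahler forms on a neighborhood $U$
of $\varpi^{-1}(0)$, each the curvature form of a metric on $-K_U$. Then no
bubble of $(U,\omega_i)$ concentrates on $\varpi^{-1}(0)$.
\end{theorem}

We first record a numerical form of the classical description of the fibers of
a ruled surface.

\begin{lemma}\label{lem:fiber}
Let $K,D_1,\dots,D_r$ be elements of an integral lattice with
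$D_i\cdot D_j\ge0$ for $i\ne j$. Form the graph with $D_i\cdot D_j$ edges
between $i$ and $j$, and suppose that it is connected. Suppose that the numbers
$\delta_j=1+\frac12(D_j^2+K\cdot D_j)$ are nonnegative integers, and that some
$D=\sum m_jD_j$ with all $m_j>0$ satisfies $K\cdot D=-2$ and $D\cdot D_j=0$ for
all $j$. Then all $\delta_j$ vanish and the graph is a tree. If $r\ge2$, then
$D_j^2<0$ for all $j$ and
\[
-\sum_jD_j^2\le3r-4 .
\]
\end{lemma}

\begin{proof}
If $r=1$, then $D_1^2=0$ and $K\cdot D_1<0$, so $\delta_1=0$. Let $r\ge2$. By
connectedness, $m_jD_j^2=-\sum_{i\ne j}m_iD_i\cdot D_j<0$. Some element, say
$D_r$, has $K\cdot D_r<0$, and then $\delta_r\ge0$ forces
$D_r^2=K\cdot D_r=-1$.

For $j<r$ put $e_j=D_j\cdot D_r$ and $D_j'=D_j+e_jD_r$. Then
$D=\sum_{j<r}m_jD_j'$, and
\[
D_i'\cdot D_j'=D_i\cdot D_j+e_ie_j,\qquad
\delta_j'=\delta_j+\tfrac12e_j(e_j-1).
\]
So $K,D_1',\dots,D_{r-1}'$ satisfy the hypotheses. By induction $\delta_j'=0$,
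whence $\delta_j=0$ and $e_j\le1$. The new graph is a tree, so at most two of
the $e_j$ are nonzero, and the old graph is obtained from it by adding a leaf
or subdividing an edge. Finally,
\[
-\sum_{j\le r}D_j^2=-\sum_{j<r}(D_j')^2+1+\sum_{j<r}e_j^2 .
\]
This equals $2$ when $r=2$, and it grows by at most $3$ at each further step.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:nobubble}]
We may assume that $U=U_4$. Suppose that a bubble $N$ concentrates on
$\varpi^{-1}(0)$. The group $H_2(U;\Z)$ is generated by the curves in
$\varpi^{-1}(0)$. These consist of no curve, one $(-1)$-curve, one $0$-curve,
or two $(-1)$-curves meeting once. In every case the self-intersection of a
class is minus a perfect square, so it is never $-2$. Thus $N$ is of type (B).

(i) \emph{Compactification.} We claim that $\omega_i|_{U_1}$ extends to a
K\"ahler form on $M$. Let $\omega_M$ be the curvature of a positive metric on
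$-K_M$, so that $\omega_i=\omega_M+\ddb\varphi$ on $U_4$. Let $\chi$ be a
cutoff on $\C^l$, equal to one for $|z|\le2$ and to zero for $|z|\ge3$. Let
$\eta\ge0$ be a closed $(1,1)$-form on $\CP^l$ which vanishes for $|z|\le1$ and
is positive elsewhere. For instance, take $\eta=\ddb G(\log(1+|z|^2))$, where
$G$ is convex, vanishes exactly on $(-\infty,\log2]$, and is affine near
$+\infty$. Consider
\[
\omega_M+\ddb\bigl((\chi\circ\varpi)\varphi\bigr)+A\,\varpi^*\eta,\qquad A>0 .
\]
This form equals $\omega_i$ on $U_1$, and it is positive except possibly over
$\{2\le|z|\le3\}$. There its restriction to $\ker d\varpi$ is that of
$(1-\chi)\omega_M+\chi\omega_i$. So it is positive everywhere when $A$ is
large.

If $l=1$, let $\Phi$ be the fiber over $\infty$. If $l=2$, blow up a point of
the line at infinity, changing the K\"ahler form only near that point, and let
$\Phi$ be the strict transform of the line. In both cases we obtain a compact
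K\"ahler surface $M'\supset(U_1,\omega_i)$ with $b_2(M')\le3$. It contains a
smooth rational curve $\Phi$ which is disjoint from $U_1$ and has $\Phi^2=0$.

(ii) \emph{Surgery.} Choose a far annulus in the end of $N$, and then take $i$
large. We obtain a rational homology ball embedded in $U_1$, whose boundary has
a collar $\mathcal A=\{1\le|z|\le2\}/\Gamma$. On $\mathcal A$ a constant
multiple of $\omega_i$ is as close as we like to the flat form
$\omega_{\rm E}$. Since $H^2(\mathcal A;\R)=0$, this multiple equals
$\omega_{\rm E}+d\alpha$ with $\alpha$ small in $C^1$. Cutting off $\alpha$
gives a symplectic form which is unchanged near $|z|=2$ and flat near $|z|=1$.

Remove the rational homology ball bounded by $\{|z|=1\}$, and glue in the
minimal resolution of $\{|z|\le1\}/\Gamma$. The latter has a toric symplectic
form which is flat near the boundary, obtained by making small cuts at the
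corner of the moment cone. The result is a closed connected symplectic manifold
$\widetilde M$ with
\[
b_2(\widetilde M)=b_2(M')+k\le k+3 .
\]
It contains the chain $C_1,\dots,C_k$ and, disjointly, the sphere $\Phi$.
Choose a compatible almost complex structure for which all these spheres are
holomorphic.

(iii) \emph{The fiber through the chain.} Since $\Phi$ is an embedded
symplectic sphere of square zero, every point of $\widetilde M$ lies on a
connected nodal holomorphic sphere in the class $[\Phi]$. This is McDuff's
theorem \cite{McD} together with Gromov compactness; see also
\cite[Section~9.4]{MS}. Take such a curve through a point of $C_1$, and write
its image as $D=\sum_{j=1}^rm_jD_j$ with distinct simple components $D_j$.

We have $D\cdot C_j=0$ for all $j$. By positivity of intersections, every $C_j$
which meets $D$ is a component of $D$. Hence $D$ contains the whole chain, and
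$r\ge2$ because $D^2=0$. Also $\Phi\cdot D_j\ge0$ and $\Phi\cdot D=0$, so
$D\cdot D_j=\Phi\cdot D_j=0$ for all $j$. By the adjunction formula,
Lemma~\ref{lem:fiber} applies with $K$ the canonical class. Together with
\eqref{eq:wahl} it gives
\[
(3k+1)+(r-k)\le3r-4,\qquad\text{so that}\qquad r\ge k+3 .
\]
On the other hand, for real numbers $t_j$,
\[
\Bigl(\sum_jt_jm_jD_j\Bigr)^2=-\sum_{i<j}(t_i-t_j)^2m_im_j\,D_i\cdot D_j .
\]
Thus a linear relation among the classes $[D_j]$ would be a multiple of
$\sum m_j[D_j]=0$, whereas $[\Phi]\ne0$. So these classes are independent. They
lie in the hyperplane orthogonal to $[\Phi]$, and therefore
$r\le b_2(\widetilde M)-1\le k+2$. This is a contradiction.
\end{proof}

\begin{corollary}\label{cor:dimY}
In the situation of Theorem~\ref{thm:bubble}, $\dim Y=1$, and $E$ is a del
Pezzo surface which is a connected component of $S$.
\end{corollary}

\begin{proof}
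The action identifies a neighborhood of $y$ in $Y$ with the product of a disc
and a neighborhood of $y$ in $\pi(S)$. So $\pi(S)$ is normal of dimension
$\dim Y-1$. Every compact curve $C\subset S$ has $K_S\cdot C<0$, so by
adjunction every negative curve in $S$ is a $(-1)$-curve.

If $\dim Y=3$, then $\pi|_S$ is bimeromorphic near $E$, and the curves in $E$
have negative definite intersection matrix. Two such $(-1)$-curves cannot meet.
So $E$ is a point or a single $(-1)$-curve.

If $\dim Y=2$, then near $E$ the map $\pi|_S$ is a fibration over a disc. Its
general fiber is a smooth rational curve, of anticanonical degree two. The
fiber over $y$ is not a double curve $2C$, since $C^2=0$ and $K_S\cdot C=-1$
would contradict adjunction. So it is a smooth rational curve or a union of two
$(-1)$-curves meeting once.

In all these cases a neighborhood of $E$ is biholomorphic to a neighborhood of
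$\varpi^{-1}(0)$ in a model. This contradicts Theorem~\ref{thm:nobubble}. Hence
$\dim Y=1$, the set $\pi(S)$ is finite, and $E$ is a compact component of $S$
with positive anticanonical bundle.
\end{proof}

\section{Del Pezzo Fibers}\label{sec:dP}

The main result of this section concerns paths which solve the normalized
K\"ahler--Ricci flow $\partial_s\psi=u(\psi)$ up to an error. No bound on the
derivatives of the error is assumed.

\begin{theorem}\label{thm:flow}
Let $\psi_s$, $s\ge s_0$, be a smooth path of potentials on a del Pezzo surface
$F$, and put $\varepsilon(s)=\sup_F|\partial_s\psi_s-u(\psi_s)|$. Suppose that
\[
\sup_{s\ge s_0}\,\sup_F|u(\psi_s)|<\infty\qquad\text{and}\qquad
\int_{s_0}^\infty\varepsilon(s)\,ds<\infty .
\]
Then there are $\gamma_s\in\Aut(F)$ such that
$\gamma_s^*\mu(\psi_s)\asymp dV$, uniformly in $s$.
\end{theorem}

It suffices to find $\gamma_s$ with
\begin{equation}\label{eq:L2}
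\bigl\|\gamma_s^*\mu(\psi_s)/dV\bigr\|_{L^2(dV)}\le C .
\end{equation}
Indeed, $\MA(\psi_s)\le C\mu(\psi_s)$, so \eqref{eq:L2} and (P1) bound the
oscillation of $\gamma_s^*\psi_s-\psi_*$. We prove \eqref{eq:L2} in the next
two subsections.

\subsection{Surfaces of Degree at Most Five}

Such a surface has no nonzero holomorphic vector fields, and it is
K\"ahler--Einstein by Tian \cite{Tia}. Let $\mathcal E$ be the Monge--Amp\`ere
energy, defined by $d\mathcal E=\MA$ and $\mathcal E(\psi_*)=0$. The
Moser--Trudinger inequality \cite{PSSW} gives $\delta>0$ with
\[
\cL(\psi)-\mathcal E(\psi)\ge
\delta\bigl(\sup(\psi-\psi_*)-\mathcal E(\psi)\bigr)-C
\]
for all potentials $\psi$. Along our path,
\[
\frac d{ds}(\cL-\mathcal E)=\int\partial_s\psi\,(\mu-\MA)
\le\int u\,(e^{-u}-1)\,\MA+2\varepsilon\le2\varepsilon .
\]
So the functions $\varphi_s=\psi_s-\psi_*-\sup(\psi_s-\psi_*)$ have bounded
energy. On a set of sup-normalized functions of bounded energy the integrals
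$\int e^{-2\varphi}dV$ are bounded, by the uniform Skoda theorem
\cite[Lemma~6.4]{BBGZ}. Since $\int e^{-\varphi_s}dV\ge1$, this proves
\eqref{eq:L2} with $\gamma_s=\mathrm{id}$.

\subsection{Toric Surfaces}

A del Pezzo surface of degree at least six is toric, and $-K_F$ is very ample.
On the open torus we trivialize $-K_F$ by
$z_1\partial_{z_1}\wedge z_2\partial_{z_2}$, and we put
$x=(\log|z_1|^2,\log|z_2|^2)$. Potentials then become functions, and $e^{-\psi}$
is integrated against Haar measure. There is a lattice polygon $P$, with $0$ in
its interior, such that $V_k$ has the basis $z^\alpha$,
$\alpha\in kP\cap\Z^2$. Each potential differs by a bounded function from
\[
\Theta(x)=\max_{y\in P}\langle y,x\rangle\asymp|x| .
\]

Let $\xi_k\in\R^2$ minimize
$d_k^{-1}\sum_\alpha e^{-\langle\xi,\alpha\rangle/k}$, and call the minimum
$e^{-H_k}$. These convex functions of $\xi$ converge to the proper strictly
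convex function $|P|^{-1}\int_Pe^{-\langle\xi,y\rangle}dy$. So $\xi_k$
converges, and $H_k$ converges to a number $H_*$. The weights
$p_\alpha=d_k^{-1}e^{H_k-\langle\xi_k,\alpha\rangle/k}$ satisfy
$p_\alpha\asymp d_k^{-1}$ and
\begin{equation}\label{eq:weights}
\sum p_\alpha=1,\qquad\sum p_\alpha\alpha=0,\qquad
\sum p_\alpha\log(d_kp_\alpha)=H_k .
\end{equation}
We shall use Gibbs' inequality for probability measures $\mu$ and $\nu$:
\begin{equation}\label{eq:gibbs}
\int v\,\mu\le\int\log\frac\mu\nu\;\mu+\log\int e^v\,\nu .
\end{equation}

The following is a case of the known lower bound for the $H$-functional
\cite{TZZZ,He,DS}. We include a proof in our normalization.

\begin{lemma}\label{lem:H}
Every potential satisfies $H(\psi)\ge H_*$.
\end{lemma}

\begin{proof}
Choose the orthonormal basis in (P2) so that $\varsigma_\alpha$ involves only
monomials $z^\beta$ with
$\langle\xi_k,\beta\rangle\ge\langle\xi_k,\alpha\rangle$. Put
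\[
\phi_r=\frac1k\log\sum_\alpha
e^{r\langle\xi_k,\alpha\rangle}|\varsigma_\alpha|^2 .
\]
For $r\ge0$ we have
$\phi_r\le\frac1k\log\sum_\beta e^{r\langle\xi_k,\beta\rangle}|z^\beta|^2+C_k$,
and the right side is the pullback of a fixed potential by an element of the
torus. So the convex function $\cL(\phi_r)$ is bounded above for $r\ge0$. Its
derivative at zero, $\int\dot\phi_0\,\mu(\phi_0)$, is therefore nonpositive.

At each point, $\dot\phi_0$ is the average of the numbers
$\langle\xi_k,\alpha\rangle/k$ with weights proportional to
$|\varsigma_\alpha|^2$. Jensen's inequality gives
$\int e^{-\dot\phi_0}\nu_k(\psi)\le e^{-H_k}$. By \eqref{eq:gibbs} with
$v=-\dot\phi_0$, the entropy of $\mu(\phi_0)$ relative to $\nu_k(\psi)$ is at
least $H_k$. Let $k\to\infty$ and use (P2).
\end{proof}

Order $\Z^2$ lexicographically. A section is \emph{monic of order $\alpha$} if
it lies in $z^\alpha+\operatorname{span}\{z^\beta:\beta>\alpha\}$. For a given
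$k$, choose an integer $\ell$ so large that $w(\alpha)=\ell\alpha_1+\alpha_2$
is strictly increasing on $kP\cap\Z^2$. Put
$\Lambda_\tau(z_1,z_2)=(\tau^\ell z_1,\tau z_2)$. If $\varsigma\in V_k$ is
monic of order $\alpha$, then $\tau^{-w(\alpha)}\Lambda_\tau^*\varsigma$ is
polynomial in $\tau$ and equals $z^\alpha$ at $\tau=0$.

Let $\mathcal N\subset GL(V_1)$ be the unipotent group of all $n$ such that
$nz^\alpha$ is monic of order $\alpha$ for every $\alpha\in P\cap\Z^2$. For
$n\in\mathcal N$ define the potential $\phi^n=\log\sum_\alpha|nz^\alpha|^2$.

\begin{lemma}\label{lem:proper}
For every $C$ there is $C'$ with the following property. If $n\in\mathcal N$
and $\cL(\phi^n)\le C$, then $|\gamma^*\phi^n-\psi_*|\le C'$ for some
$\gamma\in\Aut(F)$.
\end{lemma}

\begin{proof}
Let $G\subset\mathcal N$ be the stabilizer of the anticanonical image
$F\subset\mathbb P(V_1^*)$. It is a unipotent algebraic group. Each of its
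elements has the form $c\gamma^*$ with $c\in\C^*$ and $\gamma\in\Aut(F)$. Here
$c$ is an algebraic character of $G$, so $c=1$. Note that
$\phi^{\gamma^*n}=\gamma^*\phi^n$.

Fix $\Lambda_\tau$ as above for $k=1$, and write
$n_\tau=\Lambda_\tau^*\,n\,(\Lambda_\tau^*)^{-1}$. This action of $\C^*$
preserves $G$ and has positive weights on $\operatorname{Lie}\mathcal N$. Let
$\mathfrak m$ be an invariant complement of $\operatorname{Lie}G$, with a
Hermitian norm for which the weight spaces are orthogonal. The set
$G\exp\mathfrak m$ is invariant and contains a neighborhood of the identity, so
it is all of $\mathcal N$. It therefore suffices to show that the function
\[
\mathcal F(A)=\cL(\phi^{\exp A})-\cL(\phi^{\mathrm{id}}),\qquad
A\in\mathfrak m,
\]
tends to infinity as $|A|\to\infty$.

Let $n=\exp A$ and $\tau=e^r$. Then $\phi^{n_\tau}=\Lambda_\tau^*\phi_r$, where
\[
\phi_r=\log\sum_\alpha e^{-2rw(\alpha)}|nz^\alpha|^2 .
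\]
By (P4), $r\mapsto\mathcal F(A_{e^r})$ is convex. It tends to zero as
$r\to-\infty$, so it is nondecreasing and $\mathcal F\ge0$.

Suppose that $\mathcal F(A)=0$. Then $\cL(\phi_r)$ is constant for $r\le0$. By
(P4), the Fubini--Study form pulls back to a degenerate form under the map
$(z,\tau)\mapsto[\tau^{-w(\alpha)}nz^\alpha]_\alpha$ for $0<|\tau|\le1$. So the
generator of this diagonal one-parameter group is tangent to the embedded
surface. In other words, $n\Lambda_\tau^*n^{-1}$ preserves
$F\subset\mathbb P(V_1^*)$. So does $\Lambda_\tau^*$, and hence
$n_\tau n^{-1}\in G$. Letting $\tau\to0$ gives $n\in G$, so $A=0$.

Consequently $\mathcal F\ge2\delta>0$ on the unit sphere of $\mathfrak m$.
Choose $r_0>0$ with $\mathcal F(A_{e^{-r_0}})\le\delta$ whenever $|A|=1$. By
convexity, $\mathcal F(A_{e^r})\ge\delta r/r_0$ for $r\ge0$ and $|A|=1$. Every
point outside the unit ball has the form $A_{e^r}$, which proves the lemma.
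\end{proof}

\begin{proof}[Proof of \eqref{eq:L2} for toric $F$]
Constants below are independent of $s$ and $k$.

(i) \emph{An almost monotone quantity.} Let $\varsigma_\alpha\in V_k$ be the
monic section of order $\alpha$ which minimizes
$\int|\cdot|^2e^{-k\psi_s}dV$, and call the minimum $e^{kc_\alpha(s)}$. The
$\varsigma_\alpha$ are mutually orthogonal. Hence the probability measures
$\nu_\alpha=|\varsigma_\alpha|^2e^{-kc_\alpha-k\psi_s}dV$ have average
$\nu_k(\psi_s)$. Differentiating the minimum gives
$\dot c_\alpha=-\int\partial_s\psi\,\nu_\alpha$. By \eqref{eq:gibbs},
\eqref{eq:weights} and Jensen's inequality,
\[
\sum_\alpha p_\alpha\dot c_\alpha
\le H_k+\log\Bigl(d_k^{-1}\sum_\alpha e^{\dot c_\alpha}\Bigr)
\le H_k+\log\int e^{-\partial_s\psi}\,\nu_k(\psi_s).
\]
Since $\int e^{-u}\MA=1$, (P2) shows that the right side is at most
$H_*+\varepsilon(s)+o(1)$ as $k\to\infty$, uniformly on bounded intervals of
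$s$. By Lemma~\ref{lem:H},
\[
\frac d{ds}\cL(\psi_s)=\int\partial_s\psi\,\mu\le-H(\psi_s)+\varepsilon(s)
\le-H_*+\varepsilon(s).
\]
Also $c_\alpha(s_0)\le C$, by comparison with the section $z^\alpha$.

Now fix $s$ and write $\psi=\psi_s$. We add the two inequalities, integrate
over $[s_0,s]$, and use (P2) once more. For all sufficiently large $k$, we
obtain
\begin{equation}\label{eq:two}
\cL(\psi)+\sum_\alpha p_\alpha c_\alpha\le C,\qquad
\frac1k\log\sum_\alpha e^{-kc_\alpha}|\varsigma_\alpha|^2\le\psi+1 .
\end{equation}
Fix such a $k$. From here on we use only \eqref{eq:two} and the fact that each
$\varsigma_\alpha$ is monic of order $\alpha$.

(ii) \emph{Normalization by the torus.} We may add a constant to $\psi$. We may
also pull back $\psi$ and the $\varsigma_\alpha$ by a positive real element of
the torus, and rescale the sections so that they remain monic. These operations
allow us to add any affine function of $\alpha/k$ to $c_\alpha$. By
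\eqref{eq:weights} they preserve \eqref{eq:two}.

Let $c$ be the largest convex function on $P$ with $c(\alpha/k)\le c_\alpha$.
We may thus assume that $c\ge c(0)=0$. Put $I=\sum p_\alpha c_\alpha\ge0$. For
$y\in\frac34P$ we have $c\ge c(y)$ on the part of $P$ on one side of a line
through $y$. That part contains a half-disc of fixed radius, so its $p$-mass is
bounded below when $k$ is large. Hence $c\le C_1I$ on $\frac34P$, for some
$C_1\ge1$. By convexity, $c\le\delta C_1I$ on $\frac34\delta P$ for
$0<\delta\le1$. It follows that
\begin{equation}\label{eq:legendre}
\max_\alpha\Bigl(\frac{\langle\alpha,x\rangle}k-c_\alpha\Bigr)
=\max_{y\in P}\bigl(\langle y,x\rangle-c(y)\bigr)
\ge\tfrac34\delta\,\Theta(x)-\delta C_1I .
\end{equation}

(iii) \emph{Degeneration to monomials.} Consider the smooth plurisubharmonic
family of potentials
\[
\phi_\tau=\frac1k\log\sum_\alpha e^{-kc_\alpha}
\bigl|\tau^{-w(\alpha)}\Lambda_\tau^*\varsigma_\alpha\bigr|^2,\qquad\tau\in\C .
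\]
We have $\phi_1\le\psi+1$, and $\phi_\tau=\Lambda_\tau^*\phi_1$ when
$|\tau|=1$. The potential $\phi_0$ dominates the left side of
\eqref{eq:legendre}. By (P3), the maximum principle, and \eqref{eq:legendre}
with $\delta=1/(2C_1)$,
\[
\cL(\psi)+1\ge\cL(\phi_1)\ge\cL(\phi_0)\ge-\tfrac12I-C .
\]
We compare this with \eqref{eq:two}, and then take $\delta=1$ in
\eqref{eq:legendre}. The result is
\begin{equation}\label{eq:three}
I\le C,\qquad\cL(\psi)\le C,\qquad\phi_0\ge\tfrac34\Theta-C .
\end{equation}

(iv) \emph{Descent to $V_1$.} Give $V_1$ the norms
$\|v\|_\tau^2=\int|v|^2e^{-2\phi_\tau}$. For $\alpha\in P\cap\Z^2$, let
$v_\alpha\in V_1$ be the monic section of order $\alpha$ with least norm
$\|\cdot\|_1$. The functional
$\vartheta=\langle\cdot,v_\alpha\rangle_1/\|v_\alpha\|_1^2$ satisfies
$\vartheta(z^\alpha)=1$, and $\vartheta(z^\beta)=0$ for $\beta>\alpha$.
Therefore
\[
\vartheta_\tau(z^\beta)=\tau^{w(\alpha)-w(\beta)}\vartheta(z^\beta)
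\]
defines a polynomial family in $V_1^*$. It satisfies $\vartheta_0(z^\alpha)=1$,
and $\|\vartheta_\tau\|_\tau=\|v_\alpha\|_1^{-1}$ when $|\tau|=1$. By (P3),
\[
\|v_\alpha\|_1^{-1}\ge\|\vartheta_0\|_0\ge\|z^\alpha\|_0^{-1}.
\]
By \eqref{eq:three}, $\|z^\alpha\|_0^2\le C\int_{\R^2}e^{-\Theta/2}dx\le C$.
Define $n\in\mathcal N$ by $nz^\alpha=v_\alpha$. Since $\phi_1\le\psi+1$, we
conclude that
\begin{equation}\label{eq:four}
\int_Fe^{\phi^n-2\psi}\le C .
\end{equation}

The Cauchy--Schwarz inequality gives
$(\int e^{-\psi})^2\le\int e^{\phi^n-2\psi}\int e^{-\phi^n}$. Hence
$\cL(\phi^n)\le2\cL(\psi)+C\le C$. Let $\gamma$ be given by
Lemma~\ref{lem:proper}. Pulling back \eqref{eq:four} by $\gamma$ bounds
$e^{-\gamma^*\psi}/dV$ in $L^2(dV)$. Since $\cL(\psi)\le C$, this proves
\eqref{eq:L2}, and with it Theorem~\ref{thm:flow}.
\end{proof}

\subsection{The Reduced Flow of a Shrinker}

\begin{proposition}\label{prop:reduced}
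Let $h\in\{h_1,\dots,h_m\}$, and let $F$ be a compact component of $\{h=1\}$.
Put $\omega_t=(\Psi_t^*\omega)|_F$. For large $t$ there are
$\gamma_t\in\Aut(F)$ such that $\gamma_t^*\omega_t^2\asymp dV$, uniformly
in $t$.
\end{proposition}

\begin{proof}
Pull everything back by the local biholomorphism $F\times\C\to X$,
$(x,\zeta)\mapsto\Psi_\zeta(x)$, and write $\zeta=t+\sqrt{-1}\theta$. Then
$\nabla f=\partial_t$, and all data are independent of $\theta$. Define
potentials $\phi_t$ on $F$ by
\begin{equation}\label{eq:phi}
e^{-f}\omega^3=e^{-\phi_t}\wedge dt\wedge d\theta .
\end{equation}
Then $\omega=\ddb\phi$ on $F\times\C$. Differentiating \eqref{eq:phi} along
$\nabla f$ gives
\begin{equation}\label{eq:ode}
\dot\phi=-L_ff=2f-6,\qquad\ddot\phi=2|\nabla f|^2=2\dot\phi+12-2R .
\end{equation}
Since $R$ is bounded, $\dot\phi=Ae^{2t}+O(1)$ for $t\ge0$, where $A$ is a
continuous function on $F$. It is positive by Proposition~\ref{prop:growth}.
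The functions $2e^{-2t}(\phi_t-\phi_0)$ converge uniformly to $A$, and their
complex Hessians on $F$ are at least $-2e^{-2t}\omega_0$. So $A$ is
plurisubharmonic on the compact surface $F$, and hence constant.

For large $\sigma$, let $t=T_\sigma(x)$ be the solution of
$\dot\phi_t(x)=\sigma$. It is unique and smooth because $\ddot\phi>0$, and
\begin{equation}\label{eq:T}
T_\sigma=\tfrac12\log(\sigma/A)+O(\sigma^{-1}).
\end{equation}
Put $s=\log\sigma$, and define the Legendre transform
$\psi_s=\phi_{T_\sigma}-\sigma T_\sigma$. Then
\[
\partial_s\psi=-\sigma T_\sigma,\qquad
\psi_{j\bar l}=\phi_{j\bar l}-\dot\phi_j\dot\phi_{\bar l}/\ddot\phi .
\]
The second expression is a Schur complement of the matrix of $\omega$. So
$\psi_s$ is a potential, and at $t=T_\sigma$ we have
$\omega^3=\frac32\ddot\phi\;\omega_\psi^2\wedge dt\wedge d\theta$. There
$f=\sigma/2+3$ and $\ddot\phi=2\sigma+O(1)$. Substituting in \eqref{eq:phi}, we
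find
\[
u(\psi_s)=-\sigma T_\sigma+b(s)+O(e^{-s})=\partial_s\psi+b(s)+O(e^{-s}),
\]
where $b(s)$ depends only on $s$. By \eqref{eq:T}, the oscillation of
$u(\psi_s)$ is bounded. This function vanishes somewhere, so $|u(\psi_s)|\le C$.
After we add a primitive of $b$ to $\psi_s$, which changes neither $u$ nor
$\mu$, Theorem~\ref{thm:flow} applies.

It remains to show that $\omega_t^2\asymp\mu(\psi_s)$ when $\sigma=Ae^{2t}$. By
\eqref{eq:T},
\[
\phi_t-\sigma t-\psi_s=\int_{T_\sigma}^t(\dot\phi-\sigma)=O(\sigma^{-1}),
\]
so $\mu(\phi_t)\asymp\mu(\psi_s)$. Next,
$\omega^3=3|\nabla t|^{-2}\omega_t^2\wedge dt\wedge d\theta$, and so
\eqref{eq:phi} gives
\[
3\,\omega_t^2=|\nabla t|^2e^fe^{-\phi_t}.
\]
On $F\times\{t\}$ the oscillation of $f$ is bounded, because $A$ is constant.
Moreover $1\le|\nabla t|\,|\nabla f|\le C$. The lower bound follows from
$dt(\nabla f)=1$. The upper bound follows from Proposition~\ref{prop:growth},
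since $|h|=e^{at}\asymp f^{a/2}$, where $a$ is the weight of $h$. As
$\int_F\omega_t^2$ does not depend on $t$, we obtain
$\omega_t^2\asymp\mu(\phi_t)$.
\end{proof}

\section{Boundedness of the Curvature Tensor}\label{sec:proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
(i) \emph{The curvature is bounded.} Suppose that it is not. By
Theorem~\ref{thm:bubble} and Corollary~\ref{cor:dimY}, there is a del Pezzo
component $F$ of some $\{h=1\}$ such that $(F,\omega_{t_i})$ has a bubble $N$,
where $t_i=\operatorname{Re}\zeta_i\to\infty$. We apply the automorphisms of
Proposition~\ref{prop:reduced}. This gives K\"ahler forms $\omega_i$ on $F$,
each the curvature of a potential, which satisfy $\omega_i^2\asymp dV$ and
still have a bubble $(N,Q_i,\iota_i)$.

The bundle $-3K_F$ is very ample. Let $\{v_j\}$ be a basis of its sections. In
the Hermitian metric induced by $\omega_i$ we have $\sum|v_j|^2\asymp1$ on $F$.
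The same is true for the metric induced by $Q_i\omega_i$, after all the $v_j$
are multiplied by a common constant depending on $i$. By elliptic estimates,
their pullbacks under $\iota_i$ subconverge to bounded holomorphic sections of
$-3K_N$ without a common zero.

On the universal cover of $N$ this bundle has a parallel trivialization, in
which the limit sections are bounded holomorphic functions. They are constant,
by Yau's Liouville theorem. Hence the maps $[v_j]\circ\iota_i$ converge locally
uniformly to a constant map, and the bubble concentrates on a point of $F$.
This contradicts Theorem~\ref{thm:nobubble}.

(ii) \emph{Comparison with the scalar curvature.} We may assume that $X$ is
nonflat, so that $R>0$. Put $W=|\Rm|$. By \eqref{eq:identities} there is $c>0$
such that $L_fW\ge2W-cW^2$ wherever $W>0$. The function $v=W+cW^2$ then
satisfies
\[
L_fv\ge2v+cW^2(1-2cW)\ge2v\qquad\text{where }0<W\le\frac1{2c}.
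\]

We claim that $R$ has a positive lower bound on $\{W\ge1/(2c)\}$. Otherwise,
take points of this set at which $R\to0$. By (i) and noncollapsing, the flows
\eqref{eq:flow} based at these points subconverge to a complete flow on
$(-\infty,0]$. The limit is nonflat at time zero, satisfies
$|\Rm|\le C/(1-2t)$ and $R\ge0$, and has $R=0$ at the basepoint at time zero.
By the strong maximum principle it is Ricci-flat, hence static. Letting
$t\to-\infty$ shows that it is flat. This contradiction proves the claim.

Since $v$ is bounded, we can choose $B$ such that $v\le BR$ on
$\{W\ge1/(2c)\}$ and at one further point of $X$. As $L_fR\le2R$,
Lemma~\ref{lem:max} applies with $\beta=BR$. It gives $|\Rm|\le v\le BR$ on
$X$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:infinity}]
By Theorem~\ref{thm:main}, the flow \eqref{eq:flow} is of Type~I. Write
$x_i=\Psi_{r_i}(x)$ with $r_i\to\infty$. The pointed manifolds $(X,g,x_i)$ are
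time slices of parabolic rescalings of this flow at the fixed point $x$ and the
time $\frac12$. By \cite{Nab,EMT}, a subsequence converges smoothly to a
gradient shrinker, which is K\"ahler.

Since $\Hess f$ is bounded and $|\nabla f|(x_i)\to\infty$, the fields
$\nabla f/|\nabla f|(x_i)$ subconverge to a parallel unit field. A complete
shrinker has finite fundamental group \cite{Wyl}. So the limit splits as
$\C\times Z$, as at the end of the proof of Proposition~\ref{prop:split}.
Restricting the soliton equation to $Z$ shows that $Z$ is a K\"ahler--Ricci
shrinker surface. The list is the classification of \cite{CDS,CCD,BCCD,LW}.
\end{proof}

\end{document}
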